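# Simulating Insertion-Only Algorithms in Dynamic Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** Algorithms for insertion-only graph streams have so far been adapted to dynamic streams one problem at a time. We show that when several passes are allowed, a single black-box simulation does this for a large class of algorithms.

Consider any deterministic insertion-only algorithm, for any problem, that makes $p$ passes, uses $S$ bits, and is correct however the edges are ordered and repeated in each pass. For every $\kappa\le\log n$, it yields a dynamic streaming algorithm with $O(\kappa p)$ passes and $\tilde O(Sn^{1/\kappa})$ bits. The same holds for randomized algorithms that remain correct when the order is chosen by an adversary who sees their memory. For such semi-streaming algorithms, deletions therefore cost a factor of $O(\log n/\log\log n)$ in passes, and this factor is optimal. We also simulate deterministic algorithms that need the same stream in every pass, using $(p+2)^{O(\kappa)}$ passes.

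Both simulations access the graph only by sampling from filtered sets of edges. Hence they also run in the massively parallel model, and they show that the sample-and-prune technique is universal for this class of algorithms.

## 1 Introduction

### 1.1 Graph Streaming Algorithms

A graph streaming algorithm reads the edges of an $n$-vertex graph sequentially, in one or more passes, with little memory. It is a *semi-streaming* algorithm if it uses $\tilde O(n)$ bits [FKM+05]. In the *static* (insertion-only) model the stream lists the edges. In the *dynamic* model [AGM12] it contains insertions and deletions, and the input consists of the edges that survive.

A static algorithm may act on an edge as soon as it sees it. A dynamic algorithm does not know whether that edge will survive. Dynamic algorithms are therefore usually designed separately, even when a static one is available.

### 1.2 Deletions in the Streaming Model

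Shortest paths are a typical example. Elkin and Neiman gave static algorithms for near-additive spanners and hopsets [EN19, EN16]. Elkin and Trehan [ET21] rebuilt each step of these algorithms from specially designed samplers, and obtained $(1+\epsilon)$-approximate shortest paths in dynamic streams. Assadi, Hoppenworth and Sundaresan [AHS25] later found a much faster algorithm, whose dynamic version again uses the structure of that particular algorithm.

Deletions do have a price. In one pass, a constant approximation to maximum matching takes $\tilde O(n)$ static space but $n^{2-o(1)}$ dynamic space [AKLY16]. With semi-streaming space, deletions raise the number of passes from one to $\Theta(\log\log n)$ for this problem [ABK+25], and from one to $\Theta(\log n/\log\log n)$ for minimum spanning trees [AGM12, AKZ24].

Several general simulations are known. Under assumptions on the streams they tolerate, dynamic algorithms can be converted into linear sketches [LNW14, AHLW16, KP20]. These results start from an algorithm that already handles deletions. The closest result to ours is by Feldman, Muthukrishnan, Sidiropoulos, Stein and Svitkina [FMS+10]. They convert a deterministic one-pass algorithm for a *total, single-valued* symmetric function into a mergeable summary, squaring the work space. They also show that such a conversion is impossible for promise problems and for problems with several valid outputs. Their summaries do not support deletions.

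Finally, many specific problems are solved by repeatedly sampling edges and discarding those that the sample makes redundant [Cla95, KKT95, LMSV11, KMVV13]. This technique, called *filtering* or *sample-and-prune*, works in dynamic streams. Each use of it needs a notion of redundancy and a sampling lemma for the problem at hand.

To summarize, we know of no previous method that turns a static algorithm for an arbitrary problem into a dynamic one.

### 1.3 Our Results

We give such a method. Call a static algorithm *robust* if it is correct when an adversary who sees its memory decides how the edges are ordered and repeated (Definition 2.2). Every deterministic algorithm that works for arbitrary orders and repetitions is robust. So is a randomized algorithm whose initial random choices are likely to be good for all orders at once.

We show that every robust algorithm can be simulated in dynamic streams with $O(\kappa)$ times more passes and $\tilde O(n^{1/\kappa})$ times more space. The problem may be a search, approximation or promise problem. The tradeoff is optimal up to the constant in $O(\kappa)$. The simulation is a sample-and-prune algorithm, and conversely every sample-and-prune algorithm has a robust implementation. So the two classes coincide up to polylogarithmic factors.

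As in [ET21], robustness allows the order to change between passes. Our second result removes this requirement for deterministic algorithms, at a cost polynomial in the number of passes.

As illustrations, we rederive the dynamic spanner construction of [ET21] from the static one. We also reduce the factor $\log\Lambda$ in the space needed for weighted spanners to $\mathrm{poly}(\log\log\Lambda)$, where $\Lambda$ is the aspect ratio. Removing this factor was posed as a problem in [ET21].

The results have three limits.

* The static algorithm must tolerate repeated edges. This is natural for distances, reachability, matchings and colorings, but it excludes algorithms that count edges.
* We claim nothing about randomized algorithms that are not robust.
* The simulations take exponential local time. The simulation of [FMS+10] also takes superpolynomial time.

### 1.4 Technical Overview

**Theorem 1.1** (Theorem 3.4). *If a problem has a robust static algorithm with $p$ passes and $S$ bits, then for every integer $1\le\kappa\le\log n$ it has a dynamic algorithm with $O(\kappa p)$ passes and $\tilde O(Sn^{1/\kappa})$ bits. The error probability grows by at most $n^{-c}$, for any desired constant $c$.*

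**Theorem 1.2** (Theorem 4.4). *Let $\kappa$ be constant. Suppose that a problem has a deterministic static algorithm with $p$ passes and $S$ bits, which is correct whenever all passes read the same polynomially long stream, possibly with repeated edges. Then it has a dynamic algorithm with $(p+2)^{O(\kappa)}$ passes and $(p+2)^{O(\kappa)}\cdot\tilde O(Sn^{1/\kappa})$ bits that succeeds with high probability.*

We cannot feed the surviving edges to the static algorithm, since we cannot store them. But we only need the state that it would reach on *some* legal stream.

We sample $t\gg S$ surviving edges and feed this sample to the algorithm many times. Now imagine an adversary who, before each repetition, draws a new sample conditioned on the current state. The final state has the same distribution in both experiments. Yet the adversary shows the algorithm almost every edge of the graph, because $S$ bits say little about a sample of size $t$. A likelihood-ratio test, computed from our one real sample, certifies which edges the adversary has shown. These edges are filtered out, and we continue with the remaining $O(S/t)$ fraction.

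When all passes must read the same stream, the edges that one pass needs to see must be inserted without disturbing the earlier passes. We do this by nesting the construction.

Several ingredients come from earlier work. Chakrabarti and Kale [CK16] proved lower bounds by showing that deterministic protocols cannot distinguish one repeated set from many different sets. Our analysis selects one element from each of $t$ random pairs and bounds the information about the selection. This is the supersample argument from learning theory, in the form given by Steinke and Zakynthinou [SZ20]. Adversaries who see the memory were introduced by Ajtai et al. [ABJ+22].

### 1.5 Outline

Section 2 defines the models. Section 3 simulates robust algorithms, and Section 4 simulates algorithms that need a fixed order. Section 5 gives consequences and applications to distances.

## 2 Preliminaries

### 2.1 Streaming Model

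Let $U$ be the set of possible edges, which may carry directions or weights, and let $N=|U|\ge n$. The input is a set $X\subseteq U$ with $|X|\le n^2$. A *problem* specifies the admissible inputs and a set of valid outputs for each of them.

A *dynamic stream* is a polynomially long sequence of updates $(e,\pm1)$. The updates to $e$ sum to $1$ if $e\in X$, and to $0$ otherwise.

Space is the number of bits kept between consecutive stream items. Logarithms are binary, and $\tilde O$ hides factors polylogarithmic in $N$. Throughout, $c\ge1$ is a fixed integer and $n$ is sufficiently large. We assume that $p,S\le n^2$ and $S\ge\log N$. (With more space, one can recover $X$ outright.)

A static algorithm $\mathcal A$ with $S$ bits has at most $2^S$ states, and its initial state may be random. It changes state after each edge and at the end of each pass, possibly using fresh coins. Its output is a function of its final state.

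**Definition 2.1.** A *scheduler* for $X$ is a randomized procedure with unbounded resources. Before each step it sees the state of $\mathcal A$, and it either presents an edge of $X$ or ends the pass. It is *legal* if every pass contains each edge of $X$ at least once and has length at most $n^{c+12}$.

**Definition 2.2.** $\mathcal A$ is *robust with error $\delta$* if, for every admissible $X$ and every legal scheduler for $X$, its output is valid with probability at least $1-\delta$.

The input is fixed in advance. So this asks for less than white-box robustness [ABJ+22], where the adversary also chooses the input adaptively.

### 2.2 Samplers

**Definition 2.3.** A *sample-and-prune algorithm* with $R$ rounds and $s$ bits keeps $s$ bits of memory. In each round its memory determines a *filter* $F\subseteq U$. It then receives up to $s$ independent uniform samples from $X\cap F$, or is told that this set is empty, and updates its memory.

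**Lemma 2.4.** *Suppose that $R,s\le N^{O(1)}$. With additional error at most $n^{-c-1}$, a sample-and-prune algorithm can be implemented:*

1. *in dynamic streams, with $R$ passes and $\tilde O(s)$ bits;*
2. *by a robust static algorithm, with $R$ passes and $\tilde O(s)$ bits;*
3. *if $s\ge n$, in $O(R)$ rounds of the massively parallel (MPC) model, on $n$ machines with $\tilde O(s)$ bits each.*

*Proof.* (1) Ignore all updates outside $F$. One counter detects whether $X\cap F$ is empty. For any constant $C$, the $\ell_0$-sampler of [JST11] uses $O(\log^3N)$ bits and returns an element whose distribution is within $N^{-C}$ of uniform on the support. Run $s$ independent copies.

(2) For any constant $C$, there is a hash family with $O(\log^2N)$-bit seeds under which each element of any set $Y\subseteq U$ is the unique minimum with probability $(1\pm N^{-C})/|Y|$ [Ind01]. For each sample, keep the edge of $F$ with the least hash value, breaking ties by name. The samples depend only on $X\cap F$ and the seeds, so the scheduler has no influence on them.

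(3) A coordinator broadcasts its memory in two rounds: it sends one piece to each machine, and each machine forwards its piece to all others. Each machine reports how many of its edges lie in $F$. The coordinator then draws random indices and requests the corresponding edges. ∎

### 2.3 Information

We use the following standard bound (see [BJKS04]).

**Lemma 2.5.** *Let $b$ be a uniform bit, and let $\tau$ have distribution $P_b$. Then*
$$\mathrm I(b;\tau)\ \ge\ \tfrac12\sum_\tau\Big(\sqrt{P_0(\tau)}-\sqrt{P_1(\tau)}\Big)^2 .$$

## 3 Simulating Robust Algorithms

### 3.1 General Outline

Let $\mathcal A$ be robust with error $\delta$, with $p$ passes and $S$ bits. Set
$$B=n^{1/\kappa},\qquad t=\lceil 8SB\rceil,\qquad r=(c+5)\kappa,\qquad M=n^{c+8}.$$

The simulator maintains a state $\sigma$ of $\mathcal A$, drawn initially as $\mathcal A$ would draw it. To simulate one pass, it sets $F=U$ and performs $r$ *phases* $(\sigma,F)\leftarrow\textit{Absorb}(\sigma,F)$. It then applies the end-of-pass transition of $\mathcal A$. After $p$ simulated passes it returns the output of the state $\sigma$.

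### 3.2 Procedure Absorb

For a word $z$, let $z^j$ denote $j$ consecutive copies of $z$.

> **Procedure** $\textit{Absorb}(\sigma,F)$
> 1. Request $2t$ samples $a=(a_i^0,a_i^1)_{i\in[t]}$ from $Y=X\cap F$. If $Y=\emptyset$, return $(\sigma,F)$.
> 2. Draw $b\in\{0,1\}^t$, $I\in[t]$ and $J\in\{0,\dots,M-1\}$ uniformly. Let $z=(a_1^{b_1},\dots,a_t^{b_t})$.
> 3. Run $\mathcal A$ from $\sigma$ on $z^J$. Let $\tau$ be the resulting state.
> 4. For $e\in U$, form a random word $w$ with $w_I=e$ and, independently for each $i\ne I$, with $w_i$ chosen uniformly from the pair $(a_i^0,a_i^1)$. Let $\pi_e$ be the probability that $\mathcal A$ moves from $\sigma$ to $\tau$ on $w^J$.
> 5. Call $e$ *absorbed* if $\pi_e\ge\pi_{z_I}/4$. Return $\tau$ and $F'=\{e\in F: e\text{ is not absorbed}\}$.

The probability $\pi_e$ is over $w$ and the coins of $\mathcal A$. The *record* $(\sigma,a,b,I,J,\tau)$ determines which edges are absorbed. So the simulator represents a filter by the records of the earlier phases of the current pass.

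For the next two lemmas, fix $\sigma$ and $Y\ne\emptyset$, and let $\nu$ be the uniform distribution on $Y$. Write $D=(a,b)$, and let $\sigma_j$ be the state of $\mathcal A$ after reading $z^j$ from $\sigma$. Let $a_{-i}$ denote all pairs except the $i$-th. For fixed $i$, $j$ and $a_{-i}$, put
$$P_x(\tau)=\Pr[\sigma_j=\tau\mid a_{-i},\ z_i=x].$$
When $(I,J)=(i,j)$, we have $\pi_e=P_e(\tau)$ for $e\in Y$. Note that $z_i$ has distribution $\nu$ and is independent of $a_{-i}$.

First we show that few edges remain.

**Lemma 3.1.** $\mathbb E\,|X\cap F'|\le|Y|/B$.

*Proof.* Fix $(I,J)=(i,j)$. The expected fraction of $Y$ that is not absorbed is
$$\varphi_i=\mathbb E_{a_{-i}}\,\mathbb E_{x,e\sim\nu}\sum_\tau P_x(\tau)\,\mathbf 1\big[P_e(\tau)<P_x(\tau)/4\big].$$
If $P_e(\tau)<P_x(\tau)/4$, then $\big(\sqrt{P_x(\tau)}-\sqrt{P_e(\tau)}\big)^2\ge P_x(\tau)/4$. Moreover, $(a_{-i},x,e)$ has the same distribution as $(a_{-i},a_i^0,a_i^1)$. Hence
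$$\varphi_i\le4\,\mathbb E_a\sum_\tau\Big(\sqrt{P_{a_i^0}(\tau)}-\sqrt{P_{a_i^1}(\tau)}\Big)^2 .$$
Given $a$ and $b_i$, the state $\sigma_j$ has distribution $P_{a_i^{b_i}}$. So Lemma 2.5 gives $\varphi_i\le8\,\mathrm I(b_i;\sigma_j\mid a)$. The bits $b_i$ are independent given $a$, and therefore
$$\sum_i\mathrm I(b_i;\sigma_j\mid a)\le\mathrm I(b;\sigma_j\mid a)\le S .$$
Averaging over $i$ and $j$ bounds the expected fraction by $8S/t\le1/B$. ∎

Next we show that the phase could have been produced by a stream that contains all absorbed edges.

**Lemma 3.2.** *There is a strategy for a scheduler, starting with $\mathcal A$ in state $\sigma$, that presents at most $tM$ edges of $Y$ and produces a record with the following properties.*

1. *The record has the same distribution as that of Absorb, and its last entry is the actual state of $\mathcal A$.*
2. *With probability at least $1-4|Y|^2/M$, every edge of $Y$ that the record absorbs has been presented.*

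*Proof.* Define a process with $s_0=\sigma$. For $j=0,1,\dots,M-1$, the scheduler looks at the current state $s_j$. Using fresh randomness, it draws $D_j$ from the conditional distribution of $D$ given $\sigma_j=s_j$. It presents the word $z(D_j)$ once, which takes $\mathcal A$ to a state $s_{j+1}$.

The actual strategy draws $I$ and $J$ independently of this process. It stops just after drawing $D_J$, and outputs the record $(\sigma,D_J,I,J,s_J)$.

We claim that $(D_j,s_j)$ is distributed as $(D,\sigma_j)$. If $s_j$ is distributed as $\sigma_j$, this follows from the way $D_j$ is drawn. Since $\mathcal A$ uses fresh coins, $s_{j+1}$ is then distributed as $\sigma_{j+1}$. The claim follows by induction, and it proves (1).

For (2), fix $e\in Y$ and $I=i$. In the original experiment with $J=j$, for every state $\tau$,
$$
\begin{aligned}
\Pr[\sigma_j=\tau,\ e\text{ is absorbed}]
&=\mathbb E_{a_{-i}}\mathbb E_{x\sim\nu}\Big[P_x(\tau)\,\mathbf 1[P_x(\tau)\le4P_e(\tau)]\Big]\\
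&\le4\,\mathbb E_{a_{-i}}P_e(\tau)\\
&=4|Y|\cdot\Pr[\sigma_j=\tau,\ z_i=e].
\end{aligned}
\tag{1}
$$

Define three events in the scheduler's process.

* $A_j$: the record $(\sigma,D_j,i,j,s_j)$ absorbs $e$.
* $E_j$: the $i$-th letter of $z(D_j)$ is $e$.
* $G_j$: the edge $e$ occurs in none of $z(D_0),\dots,z(D_{j-1})$.

Dividing (1) by $\Pr[\sigma_j=\tau]$ gives $\Pr[A_j\mid s_j]\le4|Y|\Pr[E_j\mid s_j]$. Given $s_j$, the draw $D_j$ is independent of $G_j$. Hence
$$\Pr[A_j\cap G_j]\le4|Y|\Pr[E_j\cap G_j].$$
The events $E_j\cap G_j$ are disjoint for distinct $j$. So the probability that $e$ is absorbed but has not been presented is
$$\frac1M\sum_{j=0}^{M-1}\Pr[A_j\cap G_j]\le\frac{4|Y|}M .$$
A union bound over $e\in Y$ completes the proof. ∎

### 3.3 Putting Everything Together

**Lemma 3.3.** *The simulator errs with probability at most $\delta+2n^{-c-1}$.*

*Proof.* Let $\mathcal S_0$ be the scheduler that follows Section 3.1, but performs each phase by the strategy of Lemma 3.2. The earlier records and the current state determine the input $(\sigma,F)$ of each phase. By Lemma 3.2(1) and induction on the phases, the records and the final state under $\mathcal S_0$ have the same joint distribution as in the simulator.

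A pass of $\mathcal S_0$ can miss an edge of $X$ in only two ways.

* The set $X\cap F$ is nonempty after $r$ phases. By Lemma 3.1 its expected size is at most $n^2/B^r=n^{-c-3}$. Over all $p\le n^2$ passes, this has probability at most $n^{-c-1}$.
* Some phase absorbs an edge of its set $Y$ without presenting it. By Lemma 3.2(2), this has probability at most $pr\cdot4n^4/M\le n^{-c-1}$.

Let $\mathcal S_1$ act like $\mathcal S_0$ until a pass is about to end with some edge missing. At that point it appends the missing edges, and in every later pass it simply lists $X$. Its passes have length at most $rtM+n^2\le n^{c+12}$, so it is legal.

Under $\mathcal S_1$, the algorithm $\mathcal A$ errs with probability at most $\delta$. The two schedulers produce the same execution except with probability $2n^{-c-1}$. ∎

The simulator uses $pr$ sampling rounds. At any time it stores at most $r$ records, each of $O(t\log N)$ bits. Together with Lemma 2.4(1), this proves the following theorem.

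**Theorem 3.4.** *Suppose that a problem has a robust static algorithm with error $\delta$, $p$ passes and $S$ bits, and let $1\le\kappa\le\log n$ be an integer. Then it has a sample-and-prune algorithm with $O(\kappa p)$ rounds and $O(\kappa Sn^{1/\kappa}\log N)$ bits. It also has a dynamic streaming algorithm with $O(\kappa p)$ passes and $\tilde O(Sn^{1/\kappa})$ bits. Both err with probability at most $\delta+n^{-c}$.*

If $\mathcal A$ tosses coins only when choosing its initial state, and its work space is $O(S)$, then the same bound covers the work space of the simulator. Indeed, $\pi_e$ can then be computed by enumerating the $2^{t-1}$ choices of $w$.

## 4 Simulating Algorithms that Need a Fixed Order

### 4.1 Overview

In this section $\mathcal A$ is deterministic and $\kappa$ is constant. We assume only that $\mathcal A$ is correct when all $p$ passes read one and the same word, of length at most $\ell_0$, whose set of letters is $X$. Set
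$$B=n^{1/\kappa},\qquad r=(c+3)\kappa,\qquad\theta=\tfrac12(p+2)^{-r},$$
$$t=\lceil2p^2(p+1)SB/\theta\rceil,\qquad\ell_d=2n^2\big((p+1)t\big)^{r-d}\quad(0\le d\le r).$$
Thus $\ell_0$ is polynomial in $n$.

We construct the word implicitly, by means of a tree. Each node is responsible for an interval of the word and for a set of edges. Whatever a node of level $k$ writes in its interval goes unnoticed in passes $1,\dots,k-1$.

Formally, a node $v$ of depth $d$ has:

* a *level* $k_v\in[p+1]$ and a set $Y_v\subseteq X$, given by a filter;
* a sequence of $\ell_d$ *slots*;
* a word $W_v(s,e)$ for every slot $s$ and every letter $e\in U\cup\{*\}$, where $*$ is a blank symbol.

An edge $e$ is *live* in slot $s$ if it occurs in $W_v(s,e)$.

The root has depth $0$, level $1$ and set $X$. At the root, $W(s,e)=e$ for an edge $e$, and $W(s,*)$ is the empty word.

A node is *absorbing* if its level is $p+1$. It is *blank* if its level is at most $p$ and either $Y_v=\emptyset$ or its depth is $r$. All other nodes are *internal*.

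### 4.2 Procedure Run

Let $v$ be an internal node of depth $d$. It has *rows* $z$ and $h^{k}$, for $k_v\le k\le p$. Each row consists of $t$ independent uniform samples from $Y_v$.

Group the slots of $v$ into *blocks* of $t$ consecutive slots. Group the blocks into $p+1$ *parts*, each of $\ell_{d+1}$ consecutive blocks. Number the parts $p+1,p,\dots,1$ from left to right.

For a block $\beta=(s_1,\dots,s_t)$ and $y\in U^t$, write $W_v(\beta,y)=W_v(s_1,y_1)\cdots W_v(s_t,y_t)$. The *proxy* of a part is the concatenation of $W_v(\beta,z)$ over its blocks.

**Checkpoints.** In each pass $k\ge k_v$, the node will have an *entry state*. Run $\mathcal A$ from this state on the proxies of parts $p+1,\dots,k+1$. The states at the block boundaries are the *checkpoints* of pass $k$.

**Witnesses.** Let $k_v\le k\le p$, and let $\beta$ be a block in a part numbered above $k$. A *$k$-witness* for $(\beta,i,e)$ is a tuple $y\in U^t$ such that:

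* $y_i=e$, and $y_j\in\{z_j,h^k_j\}$ for all $j\ne i$;
* in each of the passes $k_v,\dots,k$, the word $W_v(\beta,y)$ leads from the checkpoint before $\beta$ to the checkpoint after $\beta$.

An edge $e$ is *$k$-good* if, in each part numbered above $k$, the triple $(\beta,i,e)$ has a $k$-witness for all but a $\theta$ fraction of the slots $(\beta,i)$. By convention, $z$ with its $i$-th entry replaced by $e$ is a $(k_v-1)$-witness, and every edge is $(k_v-1)$-good.

**Children.** For $k_v\le q\le p+1$, the child $v_q$ has level $q$, and its slots are the blocks of part $q$.

For $q\le p$, the set $Y_{v_q}$ consists of the edges of $Y_v$ for which $q$ is the least $k\ge k_v$ such that the edge is not $k$-good. The remaining edges of $Y_v$ form $Y_{v_{p+1}}$. Thus every edge of $Y_{v_q}$ is $(q-1)$-good.

Define $W_{v_q}(\beta,e)=W_v(\beta,y)$, where $y$ is the first $(q-1)$-witness for some $(\beta,i,e)$ such that $e$ is live in the $i$-th slot of $\beta$. If there is no such witness, or if $e=*$, take $y=z$.

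> **Procedure** $\textit{Run}(v,k,\sigma)$, for $k_v\le k\le p$
> 1. If $v$ is blank, return the state reached from $\sigma$ on the concatenation of $W_v(s,*)$ over all slots $s$.
> 2. Store $\sigma$ as the entry state of $v$ in pass $k$. Advance $\sigma$ over the proxies of parts $p+1,\dots,k+1$.
> 3. Create the child $v_k$. If its depth is less than $r$, use one sampling round to draw its rows or to learn that its set is empty.
> 4. For $q=k,k-1,\dots,k_v$, set $\sigma\leftarrow\textit{Run}(v_q,k,\sigma)$.
> 5. Advance $\sigma$ over the proxies of parts $k_v-1,\dots,1$, and return it.

Step 3 is well defined, since $v_k$ depends only on the checkpoints of passes up to $k$. Absorbing nodes are used only in the analysis.

The simulator first draws the rows of the root. Then, for $k=1,\dots,p$, it calls $\textit{Run}(\text{root},k,\sigma)$ and applies the end-of-pass transition.

We now define the word that is being simulated. Assign $*$ to all slots of blank nodes, and assign arbitrary letters of $X\cup\{*\}$ to the slots of absorbing nodes. For a leaf $v$ with letters $e_s$, let $w(v)$ be the concatenation of the words $W_v(s,e_s)$. For an internal node, let $w(v)$ be $w(v_{p+1})w(v_p)\cdots w(v_{k_v})$, followed by the proxies of the remaining parts.

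By induction from the leaves, each $w(v)$ arises from an assignment of letters of $X\cup\{*\}$ to the slots of $v$. In particular, $w(\text{root})$ is a word over $X$ of length at most $\ell_0$.

**Lemma 4.1.** *For every call $\textit{Run}(v,k,\sigma)$ made by the simulator, the word $w(v)$ takes $\mathcal A$ from $\sigma$ to the returned state.*

*Proof.* We use induction from the leaves. The claim is immediate for blank nodes.

Let $v$ be internal. For $q>k$, the word $w(v_q)$ is a concatenation of words $W_v(\beta,y)$, where $y$ is either $z$ or a $(q-1)$-witness. Since $q-1\ge k$, each of these words leads from one checkpoint of pass $k$ to the next. So step 2 computes the correct state.

The induction hypothesis covers step 4, and step 5 reads the actual word. ∎

**Lemma 4.2.** *If every blank node has an empty set, the letters at the absorbing nodes can be chosen so that $w(\text{root})$ contains every edge of $X$.*

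*Proof.* We claim that for a node $v$ of depth $d$, each $e\in Y_v$ is live in all but a fraction $\epsilon_d=\theta(p+2)^d$ of its slots. This holds at the root.

Let $e\in Y_{v_q}$. Within part $q$ of $v$, the edge $e$ fails to be live in at most a fraction $(p+1)\epsilon_d$ of the slots. It lacks a $(q-1)$-witness in at most a fraction $\theta$ of them. If a block contains a slot with neither defect, then $e$ is live in the corresponding slot of $v_q$. Since $(p+1)\epsilon_d+\theta\le\epsilon_{d+1}$, the claim follows.

The sets of the children partition the set of their parent. So every edge of $X$ belongs to the set of some absorbing node. Since $\epsilon_d\le1/2$ and $\ell_d\ge2n^2$, it is live in at least $n^2\ge|X|$ slots of that node. We can therefore greedily assign the edges to distinct slots in which they are live. ∎

**Lemma 4.3.** *Condition on the execution up to the creation of an internal node $v$, before its rows are drawn. Then*
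$$\mathbb E\sum_{q=k_v}^{p}|Y_{v_q}|\le|Y_v|/B .$$

*Proof.* The conditioning fixes $Y_v$ and $W_v$. Fix a pass $k\ge k_v$ and a block $\beta$ in a part numbered above $k$.

Also fix all remaining randomness except the rows $z$ and $h=h^k$ of $v$. For this purpose, view each other sample as the first element of its set under an independent random ordering of $U$.

The row $h$ is not used until the checkpoints of $v$ in pass $k$ have been computed. Hence the checkpoints before and after $\beta$, in passes $k_v,\dots,k$, form a function $\Phi(z)$ with at most $2^{2pS}$ values.

For $b\in\{0,1\}^t$, let $y^b_j=z_j$ if $b_j=0$, and $y^b_j=h_j$ if $b_j=1$. Call an index $i$ *frozen* if every $b$ with $\Phi(y^b)=\Phi(z)$ has $b_i=0$.

Suppose that $i$ is not frozen, and take $b$ with $b_i=1$ and $\Phi(y^b)=\Phi(z)$. In the execution where $y^b$ replaces the row $z$, the word $W_v(\beta,y^b)$ connects the checkpoints $\Phi(y^b)$. These equal $\Phi(z)$, so $y^b$ is a $k$-witness for $(\beta,i,h_i)$.

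Now we bound the number of frozen indices. Swapping $z_j$ with $h_j$ for any set of indices $j$ preserves the distribution of the rows. So we may fix the pairs and let a uniform $b^*\in\{0,1\}^t$ select the row $z$. If $f$ indices are frozen, then at most $2^{t-f}$ vectors give the same value of $\Phi$ as $b^*$. Therefore $\mathbb E f$ is at most the entropy of this value, which is at most $2pS$.

Whether $(\beta,i,e)$ has a $k$-witness does not depend on $h_i$, and $h_i$ is uniform in $Y_v$. So for uniform $i\in[t]$ and uniform $e\in Y_v$, a witness is missing with probability at most $2pS/t$.

Average over the blocks of a part and apply Markov's inequality. A union bound over the parts shows that a uniform $e\in Y_v$ fails to be $k$-good with probability at most $2p(p+1)S/(t\theta)\le1/(pB)$. Summing over $k$ proves the lemma. ∎

### 4.3 Putting Everything Together

By Lemma 4.3, the expected total size of the sets of non-absorbing nodes falls by a factor of $B$ at each depth. At depth $r$ it is at most $n^2/B^r=n^{-c-1}$. So, except with this probability, all blank nodes have empty sets.

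In that case, Lemmas 4.1 and 4.2 show that the simulator returns the output of $\mathcal A$ on one fixed word whose set of letters is $X$. This output is valid.

At most $(p+1)^r$ nodes use a sampling round. Each stores at most $(p+1)t$ edges and $p$ states, and these data determine all filters and all words $W_v(s,e)$. Applying Lemma 2.4(1) gives the following theorem.

**Theorem 4.4.** *Let $\kappa$ be constant. Suppose that a deterministic algorithm with $p$ passes and $S$ bits solves a problem whenever all passes read the same list of the input edges, with repetitions allowed and length at most $\ell_0=n^{O(1)}$. Then the problem has a sample-and-prune algorithm, and a dynamic streaming algorithm, with $(p+2)^{O(\kappa)}$ rounds or passes and $(p+2)^{O(\kappa)}\cdot\tilde O(Sn^{1/\kappa})$ bits. Both err with probability at most $n^{-c}$.*

In particular, for constant $\kappa$, polylogarithmically many static passes become polylogarithmically many dynamic passes.

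## 5 Applications

### 5.1 The Power of Robust Algorithms

Take $\kappa=\lceil\log n/\log\log n\rceil$ in Theorem 3.4, or take $\kappa$ constant, and combine the result with Lemma 2.4.

**Corollary 5.1.** *Let $N=n^{O(1)}$.*

1. *A robust $p$-pass semi-streaming algorithm yields a dynamic semi-streaming algorithm with $O(p\log n/\log\log n)$ passes.*
2. *For every constant $\rho>0$, it also yields an $O(p)$-round MPC algorithm with $\tilde O(n^{1+\rho})$ bits per machine.*
3. *A problem has a robust semi-streaming algorithm with polylogarithmically many passes if and only if it has a sample-and-prune algorithm with $\tilde O(n)$ bits and polylogarithmically many rounds.*

The overhead in Theorem 3.4 is necessary. A minimum spanning forest has a robust one-pass algorithm with $O(n\log n)$ bits: keep a forest, and drop a heaviest edge whenever a new edge closes a cycle. In contrast, Assadi, Kol and Zhang [AKZ24] proved that for $p'=o(\log n/\log\log n)$, every $p'$-pass dynamic algorithm for this problem needs $\tilde\Omega(n^{1+1/(2p'-1)})$ bits. So $\tilde O(n^{1+1/\kappa})$ space requires $\Omega(\kappa)$ passes, and semi-streaming space requires $\Omega(\log n/\log\log n)$ passes.

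### 5.2 Near-Additive Spanners

The static algorithm of Elkin and Neiman [EN19] builds a $(1+\epsilon,\beta)$-spanner in $O(\beta)$ passes and $\tilde O(n^{1+\rho})$ space. Its only random choices decide which cluster centers are sampled, and they can be made before the first pass.

Given these choices, the distances in the graph determine which breadth-first explorations take place and which vertices they reach. The order of the stream only breaks ties, and repeated edges change nothing. So the algorithm is robust.

Theorem 3.4 with $\kappa=\lceil1/\rho\rceil$ gives a dynamic algorithm with $O(\beta/\rho)$ passes and $\tilde O(n^{1+2\rho})$ space. Up to rescaling $\rho$, this is the spanner theorem of [ET21], obtained here without any problem-specific sampler.

### 5.3 Reducing the Dependence on the Aspect Ratio

Let the edge weights lie in $[1,\Lambda]$. The dynamic algorithms for weighted spanners surveyed in [ET21] pay a factor of $\log\Lambda$ in both size and space. By Theorem 3.4, it suffices to avoid this factor in the static model, where the standard weight reduction of Klein and Subramanian [KS97] applies.

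**Corollary 5.2.** *For every integer $k\ge1$ and every $0<\epsilon\le1$, there is a dynamic streaming algorithm that makes $O(\log n)$ passes and uses $n^{1+1/k}\cdot\mathrm{poly}(\log n,\log\log\Lambda,1/\epsilon)$ bits. With high probability, it finds a spanner with stretch $(1+\epsilon)(2k-1+\epsilon)$ and $O(n^{1+1/k}\epsilon^{-1}\log(n/\epsilon))$ edges.*

*Proof.* Round each weight up to a power $\omega_i=(1+\epsilon)^i$. This costs a factor of $1+\epsilon$ in stretch, and gives $\log N=O(\log n+\log\log\Lambda+\log(1/\epsilon))$. We describe a deterministic two-pass static algorithm.

The first pass computes a minimum spanning forest $T$. Let $\mathcal C_i$ be the set of components formed by the edges of weight at most $\epsilon\omega_i/n$. These components can be read from $T$.

The second pass builds a graph $H_i$ on $\mathcal C_i$ for each $i$. It keeps an edge of weight $\omega_i$ if the components of its endpoints are currently at hop distance more than $2k-1$ in $H_i$. The output is $T$ together with all kept edges.

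*Stretch.* For an edge of weight $\omega_i$, the components of its endpoints are joined by a simple path of at most $2k-1$ edges in $H_i$. Crossing the components on this path takes fewer than $n$ edges of $T$ in total, of total weight at most $\epsilon\omega_i$. So the stretch with respect to the rounded weights is at most $2k-1+\epsilon$.

*Size.* The graph $H_i$ has girth greater than $2k$. It therefore has $O(n_i^{1+1/k})$ edges, where $n_i$ is the number of its non-isolated nodes.

The components, over all $i$, form a laminar family of fewer than $2n$ sets. If a set $C$ is non-isolated in $H_i$, the lightest edge leaving $C$ has weight in $(\epsilon\omega_i/n,\ \omega_i]$. For a given $C$, this holds for $O(\epsilon^{-1}\log(n/\epsilon))$ values of $i$. Hence $\sum_in_i=O(n\epsilon^{-1}\log(n/\epsilon))$, which gives the size bound.

The algorithm stores only its output, and it is correct for all orders and repetitions. Apply Theorem 3.4 with $\kappa=\lfloor\log n\rfloor$. ∎

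We leave open whether the simulations extend to static algorithms that require each edge to appear exactly once, and whether the number of passes in Theorem 4.4 can be made linear in $p$.
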